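\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\rH}{\mathrm H}
\newcommand{\Hf}{\mathrm H^1_{\mathrm f}}
\newcommand{\G}{\mathscr G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\fH}{\mathfrak H}
\newcommand{\e}{\mathbf e}
\newcommand{\Fr}{\mathrm{Fr}}
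\newcommand{\pr}{\mathrm{pr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\tr}{tr}

\title[Cup products at CM points and the Bloch-Kato conjecture]
{Cup products at CM points and the Bloch-Kato conjecture for modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G40; Secondary 11F11, 11F46, 11G15}
\keywords{Modular form, Selmer group, Eisenstein class, CM point, Siegel modular form}

\begin{document}
\begin{abstract}
Let $f$ be a newform of weight at least three and let $V_f$ be its $p$-adic Galois representation. Since $L(f,s)$ has a simple zero at $s=0$, the Bloch-Kato Selmer group of $V_f^\vee(1)$ should be one dimensional. For level one, Sakugawa deduced this from an unproved hypothesis on the depth filtration of the motivic Lie algebra. We prove it unconditionally, for every level, every character and every prime $p$. The proof also applies at negative integers. Together with Kato's theorem, it gives the Bloch-Kato formula for the order of $L(f,s)$ at every non-central integer.
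\end{abstract}
\maketitle

\section{Introduction}
The zeros of a motivic $L$-function at integers are expected to count extensions of $p$-adic Galois representations. Bloch and Kato gave this expectation the following form.

\begin{conjecture}[{\cite{BK}, see also \cite[Conjecture 1.1]{Sak}}]\label{conj}
For an irreducible geometric $p$-adic representation $V$ of $\Gal(\overline\Q/\Q)$, the function $L(V,s)$ continues meromorphically to $\C$, and
\[
\mathrm{ord}_{s=0}L(V,s)=\dim\Hf(\Q,V^\vee(1))-\dim\rH^0(\Q,V^\vee(1)).
\]
\end{conjecture}

Let $f$ be a normalized cuspidal newform of weight $k\geq2$, level $N_f$ and character $\epsilon_f$, with Fourier coefficients $a_n$. Let $V_f$ be its Galois representation over a finite extension $L$ of $\Q_p$. We normalize it to have weight $k-1$, so that $L(V_f,s)=L(f,s)$. The integers $s\leq0$ are non-critical, and $L(f,s)$ has a simple zero at each of them.

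For $N_f=1$, Sakugawa \cite[Theorem 1.2]{Sak} derived Conjecture \ref{conj} for $V_f$ from the \emph{depth-weight compatibility hypothesis}. This hypothesis identifies two filtrations on the fundamental Lie algebra of mixed Tate motives over $\Z$. Our aim is to remove both the hypothesis and the restriction on the level.

\begin{theorem}\label{main}
Let $f$ be a newform of weight $k\geq2$, of any level and character, and let $p$ be any prime. Let $j\geq0$ be an integer with $(k,j)\neq(2,0)$. Then
\[
\Hf(\Q,V_f(-j))=0,\qquad \dim_L\Hf(\Q,V_f^\vee(1+j))=1,
\]
and $\rH^2(\Z[1/pN_f],V_f^\vee(1+j))=0$. In particular, Conjecture \ref{conj} holds for $V_f$ whenever $k\geq3$.
\end{theorem}

The case of principal interest here is $j=0$, which contains the conclusion of Sakugawa's theorem. The other twists need no additional argument.

\begin{corollary}\label{cor}
If $k\geq3$, then Conjecture \ref{conj} holds for $V_f(n)$ for every integer $n\neq k/2$.
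\end{corollary}

Our method does not cover $(k,j)=(2,0)$; see Remark \ref{rem}. We do not prove the depth-weight compatibility itself.

Let us recall earlier results. For Dirichlet characters, the vanishing of $\rH^2$ is a theorem of Soul\'e \cite{Sou}, which rests on the finiteness of the even $K$-groups of rings of integers. Jannsen \cite{Jan} conjectured such a vanishing for general motives, in a range which corresponds here to $j\geq1$. For modular forms, Kato proved Conjecture \ref{conj} at the non-central critical integers \cite[Theorem 14.2 (1)]{Kat}. His results on Iwasawa cohomology \cite[Theorem 12.4]{Kat} give Theorem \ref{main} for all $j$ outside an unspecified finite set depending on $f$ and $p$. For a given $j$, his method requires the non-vanishing of the $p$-adic realization of a Beilinson element. This is the point at which \cite{Sak} uses its hypothesis.

We do not use Kato's Euler system in the proof of Theorem \ref{main}. Put $M=V_f^\vee(1+j)$. A modular curve carries a cohomology class $u$ attached to $f$ and an Eisenstein class $\varphi$. Their values at two isogenous CM points have a cup product in $\rH^2(\Z[1/N],M)$. The proof has three steps.
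\begin{enumerate}
\item These cup products form the Fourier coefficients of a Siegel cusp form of degree two. The Hecke eigenvalues of $\varphi$ make the coefficients grow too fast for a cusp form, so they all vanish.
\item There is a CM point at which suitable components of $u$ and $\varphi$ are both non-zero.
\item If $\Hf(\Q,V_f(-j))\neq0$, then raising the conductor of this point by a well chosen prime produces a non-zero cup product. This contradicts (1).
\end{enumerate}

Each step builds on known ideas. The series in (1) is a variant of Kudla's generating series \cite{Kud}, and can be viewed as an arithmetic version of the Yoshida lift \cite{Yos}. We prove its modularity along the lines of W.~Zhang \cite{Zha} and Bruinier--Westerholt-Raum \cite{BR}. Relations among CM cycles are obtained by restriction from a larger Shimura variety, as in \cite{YZZ}; isogeny correspondences are also used by Du \cite{Du} to prove the modularity of Heegner cycles. The idea that cup products of special units are governed by an Eisenstein quotient goes back to Sharifi \cite{Sha}. Step (2) follows the method of Cornut and Vatsal \cite{Cor,Vat}; see \cite{Bur} for related results on generalized Heegner cycles. Step (3) uses Kolyvagin's auxiliary primes and congruence relation \cite{Kol}.

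In Section \ref{s2} we introduce the classes $u$ and $\varphi$. Sections \ref{s3} and \ref{s4} contain steps (1) and (2). In Section \ref{s5} we carry out step (3) and prove the main theorem. Two facts on Siegel modular forms are collected in the Appendix.

\subsection*{Notation}
We fix embeddings $\overline\Q\subset\C$ and $\overline L\subset\C$, and write $\iota$ for complex conjugation. The ring of integers of $L$ is $\cO$. Theorem \ref{main} is insensitive to enlarging $L$. For a number field $F$, let $\G_F$ be its absolute Galois group and $\G_{F,N}$ the Galois group of the maximal extension unramified outside $N\infty$. An arithmetic Frobenius at $\ell$ is denoted by $\Fr_\ell$. We put $\e(z)=\exp(2\pi\sqrt{-1}z)$.

All our varieties and smooth sheaves over $\Q$ have models over some $\Z[1/N]$. By $\rH^i(Z,-)$ we mean the \emph{direct limit over $N$} of the \'etale cohomology of the models of $Z$. We define $\rH^i_c(Z,-)$ in the same way, with supports proper over $\Z[1/N]$. In particular $\rH^i(F,-)=\varinjlim_N\rH^i(\G_{F,N},-)$. For $i=2$ this should not be confused with the continuous cohomology of $\G_F$.

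\section{Cuspidal classes and Eisenstein classes}\label{s2}
From now on $f$, $p$ and $j$ are as in Theorem \ref{main}. We put
\[
V=V_f(-j),\qquad M=V^\vee(1),\qquad r=k-2,\qquad w=r+2j.
\]
Our assumption says that $w>0$. Recall that $V$ is odd and absolutely irreducible.

\subsection{Duality}
Let $\rH^i_c(\G_{F,N},-)$ be the compactly supported Galois cohomology that occurs in Poitou-Tate duality.

\begin{lemma}\label{duality}
Let $N$ be a multiple of $pN_f$. Then $\Hf(\Q,V)=\rH^1_c(\G_{\Q,N},V)$, and this space is dual to $\rH^2(\G_{\Q,N},M)$. Moreover $\dim\Hf(\Q,M)=1+\dim\Hf(\Q,V)$.
\end{lemma}
\begin{proof}
At every prime $v$, the Frobenius eigenvalues on the Weil-Deligne representation of $V$ have weight at least $w>0$, by Deligne's bound and local-global compatibility \cite{Car,Sai}. Hence $V$ has no invariants over any finite extension of $\Q_v$. Since also $\mathrm{Fil}^0D_{\mathrm{dR}}(V)=D_{\mathrm{dR}}(V)$, we have $\Hf(\Q_v,V)=0$ for all $v$. Poitou-Tate duality now gives the first assertion. By local duality $\Hf(\Q_v,M)=\rH^1(\Q_v,M)$, so $\Hf(\Q,M)=\rH^1(\G_{\Q,N},M)$. The last assertion is the global Euler characteristic formula.
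\end{proof}

Thus we fix $c\in\Hf(\Q,V)$, and our task is to show that $c=0$. The class $c$ defines a linear form on $\rH^2(\Q,M)$. For a number field $F$ and $\xi\in\rH^2(F,M)$, we write $\langle c,\xi\rangle_F$ for its value on $\Cor_{F/\Q}\xi$.

\subsection{The two classes}
Let $N\geq3$ be a multiple of $pN_f$. Let $Y=Y(N)$ be the moduli scheme of pairs $(E,\alpha)$, where $E$ is an elliptic curve and $\alpha\colon(\Z/N)^2\xrightarrow{\sim}E[N]$. Let $\cH$ be the smooth sheaf with fibres $\cH_E=T_pE\otimes_{\Z_p}L$, and put $\cH^i=\Sym^i\cH$. Set
\[
(W_1,i_1)=(V_f^\vee(-r),r),\qquad (W_2,i_2)=(L(1),w),
\]
\[
\Pi_N=\rH^1_c(Y,W_1\otimes\cH^r),\qquad \mathrm E_N=\rH^1(Y,W_2\otimes\cH^w).
\]
The Weil pairing gives an identification
\begin{equation}\label{pairing}
W_1\otimes\cH^r=\Hom(\cH^r(j+1),M).
\end{equation}
The geometric $\rH^0_c$ of the first sheaf and the geometric $\rH^0$ of the second vanish. So $\Pi_N$ and $\mathrm E_N$ are the Galois invariants in the corresponding geometric cohomology groups, and they can be computed over $\Z[1/N]$. We write $z(y)$ for the pull-back of a class $z$ to a point $y$. The group $\GL_2(\Z/N)$ acts by $(gz)(E,\alpha)=z(E,\alpha g)$, and $-1$ acts on both spaces by $(-1)^r=(-1)^w$.

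\begin{lemma}\label{classes}
\begin{enumerate}
\item A non-zero element of $\Pi_N$ or $\mathrm E_N$ has non-zero image in the ordinary cohomology of each geometric component of $Y$.
\item The space $\Pi=\varinjlim_N\Pi_N$ is non-zero. For a prime $q\neq p$, it is a smooth representation of $\GL_2(\Q_q)$ without non-zero $\SL_2(\Q_q)$-fixed vectors.
\item As a $\GL_2(\Z/N)$-module, $\mathrm E_N$ is the space of $L$-valued functions of parity $(-1)^w$ on the set of surjections $(\Z/N)^2\to\Z/N$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Manin-Drinfeld theorem, both geometric cohomology groups are direct sums of the interior cohomology and a boundary part. The Galois action on the boundary part of the cohomology of $\cH^i$ is abelian. Hence $\Pi$ is the multiplicity space of $V_f$ in the interior cohomology. Up to normalization, this is the finite part of the automorphic representation of $f$, which proves (2).

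The interior cohomology of $\cH^w(1)$ has non-zero weight. So the residue map identifies $\mathrm E_N$ with the Galois invariants in the boundary cohomology. The Tate curve identifies these invariants with the space in (3); see \cite{Bei} and \cite[Section 5.3]{Sak}. Finally, (1) follows because $\G_\Q$ permutes the geometric components transitively.
\end{proof}

Let $\ell\equiv-1\pmod N$ be a prime. Every supersingular point of $Y_{\F_\ell}$ is rational over $\F_{\ell^2}$, and the Frobenius of $\F_{\ell^2}$ acts on its Tate module by $-\ell$.

\begin{lemma}\label{ES}
Let $z$ belong to $\Pi_N$ or $\mathrm E_N$, and let $(W,i)$ be $(W_1,i_1)$ or $(W_2,i_2)$ accordingly. Let $\ell\equiv-1\pmod N$, and let $\Fr_\ell$ act on the factor $W$ only.
\begin{enumerate}
\item Summing over the isogenies $\pi\colon E'\to E$ of degree $\ell$, we have
\[
\sum_\pi\pi_*z(E',\pi^{-1}\alpha)=t_\ell\,z(E,\alpha),\qquad t_\ell=(-\ell)^i\Fr_\ell+\ell\,\Fr_\ell^{-1}.
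\]
The operator $t_\ell$ is the scalar $(-1)^ra_\ell$ on $W_1$ and the scalar $1-(-\ell)^{w+1}$ on $W_2$.
\item If $(E,\alpha)\in Y(\F_{\ell^2})$ is supersingular and $\pi\colon E'\to E$ has degree $\ell$, then
\[
\pi_*z(E',\pi^{-1}\alpha)=(-\ell)^i\Fr_\ell\,z(E,\alpha).
\]
This also holds for classes with integral coefficients.
\end{enumerate}
\end{lemma}
\begin{proof}
This is the Eichler-Shimura relation. Work over $\F_\ell$ and let $\phi\colon E\to E^{(\ell)}$ be the Frobenius isogeny. Pull-back by the Frobenius of $Y$ agrees with the map induced by the relative Frobenius of the coefficient sheaf. That is,
\begin{equation}\label{frob}
z(E^{(\ell)},\phi\alpha)=\Fr_\ell\,\phi_*z(E,\alpha).
\end{equation}
For $\pi=-\hat\phi$ we have $\pi\phi=-\ell$ and $\pi^{-1}\alpha=\phi\alpha$, which gives the formula in (2). For supersingular $E$ this is the only $\pi$ up to isomorphism.

The Hecke correspondence modulo $\ell$ has two components. On the first, which has degree one over $Y$, the isogeny $\pi$ is as above. On the second, which has degree $\ell$, it is a Frobenius isogeny. By \eqref{frob} they contribute the two terms of $t_\ell$. So (1) holds over $\overline\F_\ell$, hence over $\overline\Q$, hence over $\Q$. The value on $W_1$ follows because $\Fr_\ell$ has trace $a_\ell$ and determinant $\epsilon_f(\ell)\ell^{r+1}=(-1)^r\ell^{r+1}$ on $V_f^\vee$.
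\end{proof}

\section{Vanishing of cup products at CM points}\label{s3}
In this section $u\in\Pi_N$ and $\varphi\in\mathrm E_N$ are arbitrary.

Let $K$ be an imaginary quadratic field contained in $L$. Let $y=(E,\alpha)\in Y(F)$, where $F\supset K$ and $E$ has CM by $K$, the action being normalized by the Lie algebra. Then $\cH_E=\cH_E^+\oplus\cH_E^-$, where $K$ acts on $\cH_E^+$ through $K\subset L$ and on $\cH_E^-$ through the conjugate embedding. Isogenies respect this decomposition. Put
\[
\cL_E=(\cH_E^+)^{\otimes r}(j+1)=(\cH_E^+)^{\otimes(r+j)}\otimes(\cH_E^-)^{\otimes j}(1).
\]
This line is a direct summand of both $\cH_E^r(j+1)$ and $\cH_E^w(1)$. Using \eqref{pairing}, we obtain components
\[
u^+(y)\in\rH^1(F,\Hom(\cL_E,M)),\qquad\varphi^+(y)\in\rH^1(F,\cL_E).
\]

\begin{theorem}\label{vanishing}
Let $y_1,y_2\in Y(F)$ be points whose elliptic curves $E_1,E_2$ have the same order of $K$ as endomorphism ring. For every $\G_F$-isomorphism $\gamma\colon\cL_{E_2}\to\cL_{E_1}$, we have
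\[
\langle c,u^+(y_1)\cup\gamma\varphi^+(y_2)\rangle_F=0.
\]
\end{theorem}

\subsection{The generating series}
Write points of $Y\times Y$ as $(y_1,y_2)$ with $y_a=(E_a,\alpha_a)$, and let $\cH_1,\cH_2$ be the two pull-backs of $\cH$. For $n>0$ and $\mu_1\in\mathrm M_2(\Z/N)$, let $Z(n,\mu_1)$ classify triples $(y_1,y_2,x)$, where $x\colon E_2\to E_1$ has degree $n$ and $\alpha_1^{-1}x\alpha_2=\mu_1$. It is finite \'etale over each factor $Y$.

Let $T=[n,b,m]=nt_1^2+bt_1t_2+mt_2^2$ be a positive definite integral form. We identify it with the matrix $\sm{n}{b/2}{b/2}{m}$. For $\mu=(\mu_1,\mu_2)\in\mathrm M_2(\Z/N)^2$, let $Z(T,\mu)$ classify $(y_1,y_2,x_1,x_2)$ with $x_a\in\Hom(E_2,E_1)$ and
\[
\deg(t_1x_1+t_2x_2)=T,\qquad\alpha_1^{-1}x_a\alpha_2=\mu_a\quad(a=1,2).
\]
This is a finite $\Q$-scheme. Its points are the transversal intersections of branches of $Z(n,\mu_1)$ and $Z(m,\mu_2)$ with the given value of $b$. Indeed, an elliptic M\"obius transformation has derivative different from $1$ at its fixed point.

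For $x_1,x_2\in\Hom(\cH_2,\cH_1)$ and $t=(t_1,t_2)$, define a linear map $P(x_1,x_2;t)\colon\cH_2^w\to\cH_1^r(j)$ by
\[
P(x_1,x_2;t)(v^w)=(x_1v\wedge x_2v)^j\,(t_1x_1v+t_2x_2v)^r.
\]
The right side depends on $x_1$ only through $x_1v$. Hence $P$ is harmonic in $x_1$ for the quadratic form $\det$. Viewing $x=(x_1,x_2)$ as a column and $t$ as a row, we have
\begin{equation}\label{equiv}
P(gx;t)=\det(g)^jP(x;tg)\qquad(g\in\GL_2).
\end{equation}

\begin{definition}\label{defA}
We put
\[
A(T,\mu)=\sum_{z}\big\langle c,\,u(y_1)\cup P(x_1,x_2;t)\varphi(y_2)\big\rangle_{\Q(z)},
\]
where $z=(y_1,y_2,x_1,x_2)$ runs over the closed points of $Z(T,\mu)$.
\end{definition}

This is a homogeneous polynomial of degree $r$ in $t$. Let $\sigma=\Sym^r\otimes\det^{j+2}$ act on such polynomials by $(\sigma(g)h)(t)=\det(g)^{j+2}h(tg)$.

\begin{theorem}\label{modularity}
For each $\mu$, the series $\sum_{T>0}A(T,\mu)\e(\tr(T\Omega)/N)$ is a holomorphic Siegel cusp form of degree two and weight $\sigma$ on a congruence subgroup.
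\end{theorem}

\subsection{Proof of modularity}
The surface $Y\times Y$ is a disjoint union of pieces indexed by the ratio in $(\Z/N)^\times$ of the Weil pairings of $\alpha_1$ and $\alpha_2$. It suffices to treat the contribution of each piece. Translating $\alpha_1$, $u$ and $\mu$, we reduce to the piece $X$ on which the two Weil pairings agree. In this subsection all cycles, and $A(T,\mu)$, refer to $X$.

The lattice $(\mathrm M_2(\Z),N\det)$ has signature $(2,2)$ and discriminant form $(\mathrm M_2(\Z/N),\det/N)$. Let $\rho_g$ be its Weil representation of $\Sp_{2g}(\Z)$, which is trivial on a congruence subgroup. The geometric components of $X$ are orthogonal modular varieties for this lattice, and the $Z(n,\mu_1)$ are their special divisors. Put $S=\sm{0}{-1}{1}{0}$.

Fix $m>0$ and $\mu_2$, and let $C=Z(m,\mu_2)$, with universal isogeny $x_2$. On the sheaf $\Hom(\cH_2,\cH_1)$ we use the quadratic form $Q=\det/N$ and the bilinear form with $(x,x)=2Q(x)$. Let $\Delta$ be the Laplacian, normalized by $\Delta Q=4$. Let $R$ be a polynomial map of smooth sheaves on $C$,
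\[
R\colon\Hom(\cH_2,\cH_1)\longrightarrow\Hom(\cH_2^w,\cH_1^r(j)).
\]
Define $I_R(n,b,\mu_1)$ as in Definition \ref{defA}, with $T=[n,b,m]$ and with $R(x_1)$ in place of $P$. It is zero unless $T>0$. We extend the definition $\C$-linearly in $R$, and set
\[
\Psi_R(\tau,z)=\Big(\sum_{n,b}I_R(n,b,\mu_1)\,\e\big((n\tau+bz)/N\big)\Big)_{\mu_1},\qquad\Theta_R(\tau)=\Psi_R(\tau,0).
\]

\begin{lemma}\label{harmonic}
If $R$ is harmonic and homogeneous of degree $i$, then $\Theta_R$ converges on the upper half plane $\fH$, and $\Theta_R(-1/\tau)=\tau^{i+2}\rho_1(S)\Theta_R(\tau)$.
\end{lemma}
\begin{proof}
Put $\cV_i=\Hom(\cH_2^i,\cH_1^i)$. The matrix coefficients of $\Sym^ix$ form a basis of the harmonic polynomials of degree $i$ in $x$. So $\cV_i$ is the sheaf of harmonic tensors of degree $i$, and $R(x)=\tilde R(\Sym^ix)$ for a linear map of sheaves $\tilde R$ on $C$. The section $\Sym^ix$ on $Z(n,\mu_1)$ has a Gysin class $Z_i(n,\mu_1)\in\rH^2(X,\cV_i(1))$. We claim that
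\begin{equation}\label{genusone}
\Big(\sum_{n>0}Z_i(n,\mu_1)\e(n\tau/N)\Big)_{\mu_1}
\end{equation}
becomes a modular form of weight $i+2$ and type $\rho_1$ under every linear functional.

Suppose $i>0$. By the K\"unneth formula, the geometric cohomology of $\cV_i$ vanishes in degrees $0$ and $1$. Hence $\rH^2(X,\cV_i(1))$ injects into the geometric cohomology. The claim is then the theorem of Funke and Millson \cite[Theorem 1.1]{FM} that the generating series of Betti classes of special cycles with harmonic coefficients is a holomorphic theta series. For $i=0$ it follows from the modularity of special divisors in $\mathrm{Pic}(X)\otimes\Q$ (\cite{Bor}, \cite[Theorem 1.3]{YZZ}). There is no constant term, because the Hodge bundle of $Y$ is torsion.

Now restrict $Z_i(n,\mu_1)$ to $C$. A branch of $Z(n,\mu_1)$ which coincides with a branch of $C$ contributes a multiple of the Chern class of the normal bundle of $C$. This bundle is a pull-back of the tangent bundle of $Y$, which is torsion, so the contribution is zero. What remains is the sum over $b$ of the Gysin classes of $\Sym^ix_1$ on the finite schemes $Z([n,b,m],\mu)$.

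Since $C$ is finite over $Y$, the pull-back of $u$ to $C$ has compact support. We can therefore form
\[
u(y_1)\cup\tilde R\big(Z_i(n,\mu_1)|_C\big)\cup\varphi(y_2)\in\rH^4_c(C,M(1)).
\]
Apply the trace map $\rH^4_c(C,M(1))\to\rH^2(\Q,M)$ and pair with $c$. By the projection formula the result is $\sum_bI_R(n,b,\mu_1)$. Thus $\Theta_R$ is the image of \eqref{genusone} under a linear functional.
\end{proof}

For general $R$, put $R^\tau(x)=\big(\exp(\tau\Delta/4\pi\sqrt{-1})R\big)(\tau x)$.

\begin{lemma}\label{allR}
For every $R$, the series $\Psi_R$ converges on $\fH\times\C$, and
\begin{equation}\label{inversion}
\Theta_R(-1/\tau)=\tau^2\rho_1(S)\Theta_{R^\tau}(\tau).
\end{equation}
\end{lemma}
\begin{proof}
Every $R$ is a sum of products of powers of $Q$ with homogeneous harmonic polynomials. Moreover $\Theta_{QR}=\partial\Theta_R$, where $\partial=(2\pi\sqrt{-1})^{-1}d/d\tau$. So all $\Theta_R$ converge by Lemma \ref{harmonic}, and it suffices to deduce \eqref{inversion} for $QR$ from \eqref{inversion} for $R$. On a positive definite real quadratic space of dimension four, we have
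\[
\int R(x')\,\e\big(-Q(x')/\tau+(x,x')\big)dx'=-\tau^2R^\tau(x)\e(\tau Q(x)).
\]
Applying $\tau^2\partial$ gives $\tau^2\partial\big(\tau^2R^\tau\e(\tau Q)\big)=\tau^2(QR)^\tau\e(\tau Q)$. This is an algebraic identity, so it holds on any complex quadratic space of dimension four. Hence applying $\tau^2\partial$ to \eqref{inversion} for $R$ gives \eqref{inversion} for $QR$.

It remains to prove the convergence of $\Psi_R$. Multiplication of $R$ by $(x,x_2)$ corresponds to differentiation in $z$. We may therefore assume that $R$ is invariant under translation by multiples of $x_2$. The substitution $x_1\mapsto x_1+Nx_2$ then shows that, formally,
\[
\Psi_R=\sum_{\beta\bmod2mN}h_\beta(\tau)\theta_\beta(\tau,z),\qquad
\theta_\beta=\sum_{b\equiv\beta}\e\Big(\frac{b^2\tau}{4mN}+\frac{bz}N\Big),
\]
where the $h_\beta$ are power series in $\e(\tau/4mN)$. For each $l\geq0$ the series $\sum_\beta h_\beta\,\partial_z^l\theta_\beta(\tau,0)$ converges, being a multiple of $\Theta_{(x,x_2)^lR}$. For each $\tau_0\in\fH$ the functions $\theta_\beta(\tau_0,\cdot)$ are linearly independent. So some maximal minor of $(\partial_z^l\theta_\beta(\tau,0))_{l,\beta}$ is non-zero at $\tau_0$. By Cramer's rule, $h_\beta$ is the expansion of a meromorphic function on the unit disc which has no poles. Hence it converges.
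\end{proof}

\begin{proof}[Proof of Theorem \ref{modularity}]
Write $P$ for the polynomial $x\mapsto P(x,x_2;t)$. Apply \eqref{inversion} to each Taylor coefficient in $v$ of $R(x)=P(x)\e(v(x,x_2))$. Since $P$ is harmonic and $Q(x_2)=m/N$, we have
\[
R^\tau(x)=\e(m\tau v^2/N)\,\e(\tau v(x,x_2))\,P(\tau x+\tau vx_2).
\]
Putting $z=\tau v$ and using \eqref{equiv}, we get
\begin{equation}\label{jacobi}
\Psi_P(-1/\tau,z/\tau)=\e(mz^2/N\tau)\,\sigma\sm{\tau}{z}{0}{1}\rho_1(S)\,\Psi_P(\tau,z).
\end{equation}
Let $\Omega=\sm{\tau}{z}{z}{\tau'}$. As $\mu_2$ varies, the functions $\Psi_P$ form the coefficient of $\e(m\tau'/N)$ in the formal series
\[
\mathcal F=\Big(\sum_{T>0}A(T,\mu)\e(\tr(T\Omega)/N)\Big)_\mu.
\]
Formula \eqref{jacobi} is the transformation law of weight $\sigma$ and type $\rho_2$ under $(S,1)\in\SL_2(\Z)^2\subset\Sp_4(\Z)$.

By \eqref{equiv} we have $A(gT\,{}^tg,g\mu)=\sigma(g)A(T,\mu)$ for $g\in\GL_2(\Z)$. Since the Weil pairings agree on $X$, the scheme $Z(T,\mu)$ is empty unless $T\equiv\det(t_1\mu_1+t_2\mu_2)$ modulo $N$. These two facts give the transformation law under the Siegel parabolic subgroup. So $\mathcal F$ is a symmetric formal Fourier-Jacobi series. It is a modular form by Proposition \ref{A1}. It is cuspidal because all its components are supported on $T>0$.
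\end{proof}

\subsection{The series is zero}
\begin{proposition}\label{zero}
We have $A(T,\mu)=0$ for all $T$ and $\mu$.
\end{proposition}
\begin{proof}
Let $\ell$ be a prime congruent to $-1$ modulo $N(4nm-b^2)$. Then $T$ is anisotropic modulo $\ell$. Consider a point of $Z(\ell T,\mu)$. If $t_1x_1+t_2x_2$ is divisible by $\ell$, then $\ell$ divides $T(t)$, so $\ell$ divides $t$. Hence $x_1,x_2$ span a plane of singular maps $E_2[\ell]\to E_1[\ell]$. Such a plane has either a common kernel or a common image, and not both. Accordingly, $(x_1,x_2)$ factors uniquely as $(x_1'\pi,x_2'\pi)$ or as $(\pi x_1',\pi x_2')$, with $\deg\pi=\ell$.

Transporting the level structures by $\pi$, we see that $Z(\ell T,\mu)$ is the disjoint union of two covers of $Z(T,\mu)$ of degree $\ell+1$. We apply Lemma \ref{ES} (1) to each. The first cover multiplies $\varphi$ by $1-(-\ell)^{w+1}$. On the second we have $P(\pi x';t)=\ell^j\pi_*P(x';t)$. The adjoint of $\pi_*$ under \eqref{pairing} is $\hat\pi_*$, and $\pi\alpha=-\hat\pi^{-1}\alpha$. So the second cover multiplies $u$ by $\ell^j(-1)^rt_\ell=\ell^ja_\ell$. We obtain
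\[
A(\ell T,\mu)=\big(1-(-\ell)^{w+1}+\ell^ja_\ell\big)A(T,\mu).
\]
As $|\ell^ja_\ell|\leq2\ell^{(w+1)/2}$, the absolute value of the factor is asymptotic to $\ell^{w+1}$. On the other hand $\sigma$ has degree $w+4$. Theorem \ref{modularity} and Proposition \ref{A2} therefore give $A(\ell T,\mu)=O(\ell^{w/2+1})$. Since $w>0$, this forces $A(T,\mu)=0$.
\end{proof}

\begin{remark}\label{rem}
If $w\geq3$, which covers all $f$ of level one, Hecke's trivial bound $O(\ell^{w/2+2})$ can replace Proposition \ref{A2}. If $w=0$, the growth found above is that of a Saito-Kurokawa lift and gives no contradiction. The local vanishing used in Lemma \ref{duality} can also fail in that case.
\end{remark}

\begin{proof}[Proof of Theorem \ref{vanishing}]
Let $Z^\circ(T,\mu)\subset Z(T,\mu)$ be the locus where $x_1,x_2$ is a basis of the geometric group $\Hom(E_2,E_1)$, and let $A^\circ(T,\mu)$ be its contribution. By \eqref{equiv}, the difference $A(T,\mu)-A^\circ(T,\mu)$ is a sum of transforms of terms $A^\circ(T',\mu')$ with $\det T'<\det T$. By Proposition \ref{zero} and induction, all $A^\circ(T,\mu)$ vanish.

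For the given $y_1,y_2$, the module $\Hom(E_2,E_1)$ is invertible over the common endomorphism ring, so its degree form is primitive. Choose a basis $x_1,x_2$ with $\deg x_1$ prime to $N$. This gives a point of some $Z^\circ(T,\mu)$, with $T=[n,b,m]$ primitive and $\mu_1$ invertible. We claim that $Z^\circ(T,\mu)$ is a single closed point.

Consider any of its geometric points, and put $\vartheta=\hat x_1x_2$. As $T$ is primitive, $\Hom(E_2,E_1)$ contains isogenies of degree prime to any given prime. Hence $\End(E_2)$ has the same discriminant as $T$, and $\End(E_2)=\Z[\vartheta]$. Primitivity also gives $\ker\hat x_1\cap\ker\hat x_2=0$, so $\ker x_1=E_2[n]\cap\ker\hat\vartheta$. Furthermore $x_2=x_1\vartheta/n$ and $\alpha_1=x_1\alpha_2\mu_1^{-1}$. Thus the point is determined by $(E_2,\vartheta,\alpha_2)$. The trace $b$, the norm $nm$ and the matrix $\alpha_2^{-1}\vartheta\alpha_2=n\mu_1^{-1}\mu_2$ of $\vartheta$ depend only on $(T,\mu)$. By the main theorem of complex multiplication, $\G_\Q$ acts transitively on such triples. This proves the claim.

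Enlarging $F$ multiplies $\langle c,-\rangle_F$ by the degree, so we may assume that $x_1,x_2$ are defined over $F$. We conclude that $\langle c,u(y_1)\cup P(x_1,x_2;t)\varphi(y_2)\rangle_F=0$ for all $t$. Choose $t\in L^2\setminus\{0\}$ such that $t_1x_1+t_2x_2$ kills $\cH_{E_2}^-$. For $v=v^++v^-$, the element $x_1v\wedge x_2v$ is a fixed non-zero multiple of $v^+\wedge v^-$. Hence $P(x_1,x_2;t)$, twisted by $L(1)$, is the projection to $\cL_{E_2}$ followed by a non-zero multiple of $\gamma$. The theorem follows.
\end{proof}

\section{Non-vanishing of the two classes at a CM point}\label{s4}
In this section we find a CM point at which $u^+$ and $\varphi^+$ have non-zero components for mutually inverse characters.

\subsection{A tower of CM points}
If $p\neq3$, let $q=3$ and let $\theta$ be a primitive cube root of unity. If $p=3$, let $q=2$ and $\theta=\sqrt{-1}$. Put $K=\Q(\theta)$, and assume $K\subset L$. For $n\geq1$ put $R_n=\Z[q^n\theta]$ and $\hat R_n=R_n\otimes\hat\Z$. The order $R_1$ has discriminant $-27$ or $-16$, class number one and units $\pm1$. The group $\hat R_1^\times/\hat R_n^\times$ is cyclic of order $q^{n-1}$. It is generated by the element $1+q\theta$ placed at $q$.

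Fix an elliptic curve $E^{(1)}/K$ with endomorphism ring $R_1$, and identify its adelic Tate module with $\hat R_1$. Let $\psi\colon\G_K\to\hat R_1^\times$ be the Galois action. By the theory of complex multiplication, $\psi$ induces an isomorphism $\Gal(K^{\mathrm{ab}}/K)\cong\hat R_1^\times/\{\pm1\}$. So its image is an open subgroup of index two which does not contain $-1$.

Let $E^{(n)}\to E^{(1)}$ be the isogeny corresponding to $\hat R_n\subset\hat R_1$. We give $\hat R_n$ the basis $(q^n\theta,1)$ at $q$ and $(\theta,1)$ at the other primes. This defines points $y_n$ of $Y(N)$, compatibly for all $N$. Put $U_n=\hat R_n^\times\cap(1+N\hat R_n)$.

From now on we assume that $q$ divides $N$, that $E^{(1)}$ has good reduction outside $N$, and that $U_1\subset\psi(\G_K)$. The field $F_n=K(y_n)$ is then the fixed field of $\psi^{-1}(U_n)$. It is unramified outside $N$, and $F_\infty=\bigcup F_n$ is a pro-$q$ extension of $F_1$. The isogeny identifies $\cL_{E^{(n)}}$ with $\cL_{E^{(1)}}$. Let $\chi_0$ be the character of $\G_K$ on this line.

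\subsection{Non-vanishing for large conductor}
We use the following two results. Let $\ell\equiv-1\pmod N$ be a prime which is inert in $K$, and fix a place of $\overline\Q$ above it.
\begin{itemize}
\item (Ihara \cite{Iha}.) Let $\overline Y{}^0$ be the smooth compactification of a component of $Y(N)_{\F_{\ell^2}}$. A connected finite \'etale cover of $\overline Y{}^0$ in which all supersingular points split completely is trivial.
\item (Cornut-Vatsal \cite[Corollary 2.10 and Section 3]{CV}.) For all but finitely many $n$, the reductions of the $\G_K$-conjugates of $y_n$ include all supersingular points on the components of $Y(N)_{\F_{\ell^2}}$ which they meet.
\end{itemize}
The second result applies because the $y_n$ are distinct points of one $q$-isogeny class.

\begin{proposition}\label{nonzero}
If $z$ is a non-zero element of $\Pi_N$ or $\mathrm E_N$, then $z^+(y_n)\neq0$ for all large $n$.
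\end{proposition}
\begin{proof}
Let $(W,i)$ be as in Lemma \ref{ES}, and fix a stable lattice $W^\circ\subset W$. We may assume that $z$ comes from a class on $Y_{\Z[1/N]}$ with coefficients in $W^\circ\otimes\Sym^iT_pE$. The fibre of this sheaf at $y_n$ is $B=W^\circ\otimes\Sym^i\Z_p^2$. Up to a scalar, $z^+(y_n)$ equals $\pr\,z(y_n)$, where $\pr\colon B\to W^\circ$ is induced by a non-zero linear form $\Sym^i\Z_p^2\to\cO$ which is independent of $n$.

The Galois action on the target of $\pr$ is twisted by a character of $\G_K$, and is pure of non-zero weight. Since $q\neq p$, the image of $\G_{F_\infty}$ in this representation is open in the image of $\G_K$. So $\G_{F_\infty}$ has no non-zero invariants, and the torsion subgroups of the integral $\rH^1(F_n,-)$ are killed by one power $p^e$.

Suppose that $z^+(y_n)=0$ for infinitely many $n$. Let $m\geq1$ and $N'=Np^{2m}$. The level structure allows us to form
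\[
\xi=p^e\,\pr\,z\in\rH^1\big(Y(N')_{\Z[1/N]},W^\circ/p^m\big).
\]
This class is pulled back from $Y(Np^m)$, and the cusps have ramification index $p^m$ in $Y(N')\to Y(Np^m)$. So $\xi$ is unramified at the cusps. By assumption, it vanishes at the point $y_n$ of $Y(N')$, and at its conjugates, for infinitely many $n$.

Choose $\ell\nmid N$ such that $\Fr_\ell$ acts as $\iota$ on $K(\mu_{N'})$ and on $W^\circ/p^m$. Since $\psi(\Fr_\ell^2)=\pm\ell$ away from $\ell$, the prime $\ell$ of $K$ splits completely in the fields of definition of these points. So $\xi$ vanishes at their reductions. Over $\F_{\ell^2}$ its coefficients are constant. By the two results above, applied with level $N'$, it vanishes on a component of $Y(N')_{\F_{\ell^2}}$. By specialization and Galois conjugation, it vanishes on $Y(N')_{\overline\Q}$.

Represent $z$ on the standard component of $Y(\C)$ by a cocycle $z\colon\Gamma(N)\to B$. We have shown that $p^e\pr\,z(\gamma)\equiv0\pmod{p^m}$ for $\gamma\in\Gamma(N')$. For $\delta\in\Gamma(N)$ we have $z(\delta\gamma\delta^{-1})\equiv\delta z(\gamma)$. The maps $\pr\circ\delta$ have no common kernel, because $\Sym^i$ is irreducible. Hence $p^{e'}z\equiv0\pmod{p^m}$ on $\Gamma(N')$, with $e'$ independent of $m$.

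It follows that $p^{e'}z$ modulo $p^m$ comes from $\rH^1(\overline\Gamma,B/p^m)$, where $\overline\Gamma$ is the closure of $\Gamma(N)$ in $\SL_2(\Z_p)$. The groups $\rH^1(\overline\Gamma,B)$ and $\rH^2(\overline\Gamma,B)$ are finite, by Lazard's comparison theorem \cite{Laz} and Whitehead's lemmas. Therefore $p^{e''}z\in p^m\rH^1(\Gamma(N),B)$, with $e''$ independent of $m$. Letting $m$ grow, we find that $z$ is torsion. This contradicts Lemma \ref{classes} (1).
\end{proof}

\subsection{Matching the characters}
For a character $\chi$ of $\G_K$, put $\chi^\iota(g)=\chi(\iota g\iota)$.

\begin{theorem}\label{simult}
After enlarging $L$, there exist $N$, $u\in\Pi_N$, $\varphi\in\mathrm E_N$, an integer $n$, and a character $\chi$ of $\G_K$ which agrees with $\chi_0$ on $\G_{F_n}$, with the following properties.
\begin{enumerate}
\item The two classes
\begin{align*}
\kappa_1&=\Cor_{F_n/K}u^+(y_n)\in\rH^1(K,M\otimes\chi^{-1}),\\
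\kappa_2&=\Cor_{F_n/K}\varphi^+(y_n)\in\rH^1(K,\chi)
\end{align*}
are non-zero.
\item The character $\chi/\chi^\iota$ does not occur in $\End(M)|_{\G_K}$. In particular $\chi\neq\chi^\iota$.
\end{enumerate}
\end{theorem}
\begin{proof}
After enlarging $L$, choose a non-zero eigenvector $u_0\in\Pi$ for the commutative subgroup $\Z_q^\times\times\prod_{v\neq q}\Z_v[\theta]^\times$ of $\GL_2(\hat\Z)$. Let $\zeta$ generate the finite group $\mu_{q^\infty}(L)$. It is not a $q$th power in $L$.

Consider the $\GL_2(\Q_q)$-span of $u_0$. By Lemma \ref{classes} (2), the element $\nu=\sm1101\in\GL_2(\Q_q)$ acts non-trivially on it. Since $\nu$ is conjugate to $\nu^b$ for every $b\geq1$, its set of eigenvalues is mapped onto itself by every power map. This set is therefore all of $\mu_{q^\infty}$. Let $u$ be a non-zero vector in the span with $\nu u=\zeta u$.

Choose $N=N_0q^h$, with $q\nmid N_0$, such that $u\in\Pi_N$. For $n\geq h$, the subgroup $\hat R_n^\times/U_n$ of $\GL_2(\Z/N)$ is
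\[
D=(\Z[\theta]/N_0)^\times\times\big\{\sm ab0a\in\GL_2(\Z/q^h)\big\}.
\]
It is independent of $n$, and acts on $u$ by a character $\omega\colon D\to L^\times$ with $\omega(\nu)=\zeta$ and $\omega(-1)=(-1)^w$. The module $\Hom(R_n/N,\Z/N)$ is free of rank one over $R_n/N$. So $D$ has a free orbit on the set in Lemma \ref{classes} (3), and there is a non-zero $\varphi\in\mathrm E_N$ on which $D$ acts by $\omega^{-1}$.

Identify $G_n=\Gal(F_n/K)$ with a subgroup of $\hat R_1^\times/U_n$ by $\psi$, and put $G_n'=G_n\cap D$. An element $g\in G_n'$ fixes $E^{(n)}$ and multiplies its level structure by $g$. Hence $G_n'$ acts on
\[
u^+(y_n)\in\rH^1(F_n,M\otimes\chi_0^{-1})\quad\text{and}\quad\varphi^+(y_n)\in\rH^1(F_n,\chi_0)
\]
by $\omega$ and $\omega^{-1}$ respectively. Both classes are non-zero for large $n$, by Proposition \ref{nonzero}.

The quotient $G_n/G_n'$ is cyclic of order $q^{n-1}$, generated by an element $g_0=\pm(1+q\theta)$. For large $n$ we have $(1+q\theta)^{q^{n-1}}=a+bq^n\theta$ with $a\equiv1\pmod{q^h}$ and $q\nmid b$. So $\omega(g_0^{q^{n-1}})$ is $\zeta^b$ times a $q$th power, and is not a $q$th power in $L$. Recall that $\sqrt{-1}\in L$ if $q=2$. It follows that the polynomial $X^{q^{n-1}}-\omega(g_0^{q^{n-1}})$ is irreducible over $L$.

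Thus all characters $\eta$ of $G_n$ extending $\omega|_{G_n'}$ are conjugate over $L$. Since our two classes are defined over $L$, the $\eta$-component of $u^+(y_n)$ and the $\eta^{-1}$-component of $\varphi^+(y_n)$ are non-zero for \emph{every} such $\eta$. Choose one, adjoin its values to $L$, and put $\chi=\chi_0\eta$. This gives (1).

The element $g_0\cdot\iota g_0\iota$ lies in $\pm\Z_q^\times$, hence in $G_n'$. So $(\eta/\eta^\iota)(g_0)$ is $\eta(g_0)^2$ divided by a value of $\omega$, and its order tends to infinity with $n$. Only finitely many characters occur in $\End(M)\otimes\overline L$. Hence (2) holds for large $n$.
\end{proof}

\section{The Bloch-Kato conjecture at non-critical integers}\label{s5}
Fix the data of Theorem \ref{simult}, and write $y=(E,\alpha)$ for $y_n$ and $F$ for $F_n$. Put $z_1=u$ and $z_2=\varphi$.

Choose $\G_\Q$-stable lattices $W_a^\circ\subset W_a$. Each of $M\otimes\chi^{-1}$ and $\chi$ is the corresponding $W_a$ twisted by a character of $\G_K$. We thus get lattices $\Lambda_1$ and $\Lambda_2$ in these two representations. Let $\Lambda_0\subset V$ be the lattice for which
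\[
(\ ,\ )\colon\Lambda_0\times(\Lambda_1\otimes\Lambda_2)\to\cO(1)
\]
is perfect. All three lattices are pure of non-zero weight.

After scaling, we may assume that $c$ comes from $\rH^1_c(\G_{\Q,N},\Lambda_0)$ and that each $z_a$ is integral. We also scale the projection $(\ )^+$ so that it maps $W_a^\circ\otimes\Sym^{i_a}T_pE$ into $p^e\Lambda_a$, where $p^e$ kills the finite torsion subgroup of $\rH^1(K,\Lambda_a)$. Finally, we fix integral cocycles representing $c$, $\kappa_1$ and $\kappa_2$.

\subsection{Choice of a Frobenius element}
Let $\cN$ be the subgroup of $\G_{K,N}$ which acts trivially on $V$, $\chi$, $\chi^\iota$, $\mu_{Np^\infty}$ and the Galois closure of $F$ over $\Q$. It is normal in $\G_{\Q,N}$.

\begin{lemma}\label{cheb}
If $c\neq0$, then there is $g\in\iota\cN$ with $\big(c(g^2),\kappa_1(g^2)\otimes\kappa_2(g^2)\big)\neq0$. Moreover $c(g^2)$ is fixed by $\iota$.
\end{lemma}
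\begin{proof}
The quotient $\G_{\Q,N}/\cN$ has a faithful semisimple $p$-adic representation, so its Lie algebra is reductive. The three coefficient modules are semisimple, and have no invariants under this Lie algebra because their weights are non-zero. Hence their Lie algebra cohomology vanishes. By \cite{Laz} and inflation-restriction, $c$, $\kappa_1$ and $\kappa_2$ restrict to non-zero homomorphisms on $\cN$.

For $g=\iota h$ we have $g^2=h^\iota h$, where $h^\iota=\iota h\iota$. So $c(g^2)=(1+\iota)c(h)$ lies in the line $V^{\iota=1}$. Let $\lambda$ be the linear form on $M$ given by a generator of this line. Up to a non-zero constant, the quantity in the lemma is the product of the three homomorphisms
\[
h\mapsto(1+\iota)c(h),\qquad h\mapsto\lambda\kappa_1(h)+\lambda\kappa_1(h^\iota),\qquad h\mapsto\kappa_2(h)+\kappa_2(h^\iota),
\]
each with values in a line. A $\Q$-vector space is not a finite union of proper subspaces. It therefore suffices to show that each of them is non-zero.

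The first is non-zero because $c(\cN)$ spans the irreducible representation $V$. The span of $\kappa_1(\cN)$ is a non-zero $\G_K$-stable subspace of $M$. It cannot be the $\iota$-stable line $\ker\lambda$, so $\lambda\kappa_1\neq0$. Under conjugation by $\G_K$, the homomorphism $\lambda\kappa_1$ generates a quotient of $M^\vee\otimes\chi$, while $h\mapsto\lambda\kappa_1(h^\iota)$ generates a quotient of $M^\vee\otimes\chi^\iota$. These have no common constituent, by Theorem \ref{simult} (2). So the second homomorphism is non-zero. The third is non-zero for the same reason, since $\chi\neq\chi^\iota$.
\end{proof}

\subsection{Proof of the main theorem}
The next proposition converts the vanishing of cup products over a ramified extension into a congruence at the ramified prime. We postpone its proof to Subsection \ref{local}.

\begin{proposition}\label{key}
Let $\ell\nmid N$ be inert in $K$, and let $d$ be a power of $p$. Assume that $\Phi=\Fr_\ell^2$ acts trivially on $\Lambda_a/d$ for $a=0,1,2$. Let $K'/K$ be cyclic of degree $d$ with group $G$, unramified outside $N\ell$ and totally ramified at $\ell$. For $a=1,2$, let $\xi_a\in\rH^1(\G_{K',N\ell},\Lambda_a)$ and $\beta_a\in\Lambda_a$ satisfy the following conditions.
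\begin{enumerate}
\item $\Cor_{K'/K}\xi_a=0$.
\item The localization of $\xi_a$ at $\ell$ is the unramified class with value $d^{-1}(\Phi-1)\beta_a$ at $\Phi$.
\item $\langle c,\xi_1\cup\delta\xi_2\rangle_{K'}=0$ for all $\delta\in G$.
\end{enumerate}
Then $(c(\Phi),\beta_1\otimes\beta_2)\equiv0\pmod d$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{duality} it suffices to show that $c=0$. Suppose not, and take $g$ as in Lemma \ref{cheb}. Let $d$ be a power of $p$ such that
\begin{equation}\label{notdiv}
\big(c(g^2),\kappa_1(g^2)\otimes\kappa_2(g^2)\big)\not\equiv0\pmod d.
\end{equation}
By the Chebotarev density theorem there is a prime $\ell\nmid N$, and a place above it, with $\Fr_\ell$ as close to $g$ as we wish. Put $\Phi=\Fr_\ell^2$. We arrange that
\begin{itemize}
\item $\Fr_\ell$ acts as $\iota$ on $\mu_{Nd}$, on the Galois closure of $F$, and on $W_1^\circ/d$ and $W_2^\circ/d$;
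\item $\Phi$ acts trivially on each $\Lambda_a/d$;
\item each of $c,\kappa_1,\kappa_2$ takes the same value modulo $d$ at $\Phi$ and at $g^2$.
\end{itemize}
Then $\ell\equiv-1\pmod{Nd}$, the prime $\ell$ is inert in $K$, and it splits completely in $F/K$. The scalars $t_\ell$ of Lemma \ref{ES} are congruent to $\iota-\iota^{-1}=0$ modulo $d$. Below, $\Fr_\ell$ acts on $\Lambda_a$ through the factor $W_a^\circ$ only. Since $\Phi$ acts on $T_pE$ by $-\ell$, it acts on $\Lambda_a$ by $(-\ell)^{i_a}\Fr_\ell^2$.

The group $\G_K$ acts on the $\ell+1$ lines in $E^{(1)}[\ell]\cong E[\ell]$ through $\F_{\ell^2}^\times/\F_\ell^\times$. The inertia group at $\ell$ surjects onto this group. Let $K''/K$ be the resulting cyclic extension of degree $\ell+1$, let $K'$ be its subfield of degree $d$ over $K$, and put $F'=FK''$. Choose an isogeny $\pi\colon E'\to E$ of degree $\ell$, and let $y'=(E',\pi^{-1}\alpha)\in Y(F')$. Define
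\[
\kappa_a'=\Cor_{F'/K'}\big(\pi_*z_a(y')\big)^+\in\rH^1(\G_{K',N\ell},\Lambda_a).
\]
These classes are unramified at $\ell$, because $E'$ has good reduction there.

The group $\Gal(F'/F)$ permutes the isogenies $\pi$ simply transitively. So Lemma \ref{ES} (1) gives $\Cor_{K'/K}\kappa_a'=t_\ell\kappa_a$. This holds integrally by our choice of $p^e$. Next apply Lemma \ref{ES} (2) at every prime of $F'$ above $\ell$, and sum over these primes. Corestriction in the totally ramified extension $K''/K'$ multiplies unramified classes by the degree. Hence
\[
\kappa_a'(\Phi)=\frac{\ell+1}d(-\ell)^{i_a}\Fr_\ell\,\kappa_a(\Phi)\quad\text{in }\Lambda_a/(\Phi-1)\Lambda_a.
\]
Put $\xi_a=\kappa_a'-(t_\ell/d)\kappa_a|_{K'}$. It has corestriction zero. On $\Lambda_a$ we have
\[
(\ell+1)(-\ell)^{i_a}\Fr_\ell-t_\ell=(\Phi-1)\,\ell\,\Fr_\ell^{-1}.
\]
So condition (2) of Proposition \ref{key} holds with $\beta_a=\ell\,\Fr_\ell^{-1}\kappa_a(\Phi)$.

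We now check condition (3). By the projection formula, $\langle c,\kappa_1'\cup\delta\kappa_2'\rangle_{K'}$ is a sum of terms
\[
\big\langle c,u^+(y')\cup\gamma_h\varphi^+(hy')\big\rangle_{F'}.
\]
Here $h$ runs over the lifts of $\delta$ to $\Gal(F'/K)$, and $\gamma_h\colon\cL_{hE'}\to\cL_{E'}$ is a $\G_{F'}$-isomorphism. Each term vanishes by Theorem \ref{vanishing}. After inverting $p$ we have $\xi_a=\kappa_a'-d^{-1}\sum_{\delta\in G}\delta\kappa_a'$, so (3) follows.

Proposition \ref{key} now gives $(c(\Phi),\beta_1\otimes\beta_2)\equiv0\pmod d$. But $\beta_a\equiv-\iota\kappa_a(g^2)$, with $\iota$ acting on $W_a^\circ$. As $\Lambda_2$ has rank one and $c(g^2)$ is fixed by $\iota$, these operators change the pairing only by a sign. This contradicts \eqref{notdiv}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We have $V_f(n)^\vee(1)\cong V_{\bar f}(k-n)$, where $\bar f$ is the conjugate newform. This representation has no invariants. For $n\leq0$, the functional equation shows that $L(f,s)$ has a simple zero at $n$, and Theorem \ref{main} gives a Selmer group of dimension one. For $n\geq1$ with $n\neq k/2$ we have $L(f,n)\neq0$, by the functional equation and the non-vanishing on $\mathrm{Re}(s)\geq(k+1)/2$. The Selmer group vanishes by \cite[Theorem 14.2 (1)]{Kat} if $n\leq k-1$, and by Theorem \ref{main} for $\bar f$ if $n\geq k$.
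\end{proof}

\subsection{A local computation and the proof of Proposition \ref{key}}\label{local}
Let $s$ be a generator of the tame inertia group at $\ell$. Its image generates $G$. We choose the lift $\Phi$ in the decomposition group so that it fixes $K'$. Let $I\subset\cO[G]$ be the augmentation ideal, and let $x\cdot x'$ be the bilinear form on $L[G]$ for which $G$ is orthonormal. The formula
\[
[(s-1)x,x']=x\cdot x'\qquad(x\in\cO[G],\ x'\in I)
\]
defines a $G$-invariant pairing $I\times I\to\cO$.

By Shapiro's lemma, $\xi_a$ is a class in $\rH^1(\G_{K,N\ell},\Lambda_a\otimes\cO[G])$. By condition (1) it lifts to a class $\tilde\xi_a$ with coefficients in $\Lambda_a\otimes I$. The pairing $[\ ,\ ]$ gives an \emph{integral} class
\[
\Xi=\tilde\xi_1\cup\tilde\xi_2\in\rH^2(\G_{K,N\ell},\Lambda_1\otimes\Lambda_2).
\]
Over $L$, this pairing is a linear combination of the forms $x\cdot\delta x'$ with $\delta\in G$. Hence $\langle c,\Xi\rangle_K=0$ by condition (3). We compute the same number modulo $\cO$ by local means. The symbol $\partial$ will denote the connecting maps for $0\to\cO\to L\to L/\cO\to0$.

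The class $c$ is given by an integral cocycle together with integral trivializations at the places dividing $N$. Its lift to $\rH^1_c(\G_{K,N\ell},V)$ is obtained by adding the trivialization $v=(\Phi-1)^{-1}c(\Phi)\in V$ at $\ell$. Modulo $\Lambda_0$, this lift is therefore the image of the local class $\bar v\in\rH^0(K_\ell,V/\Lambda_0)$. By the compatibility of local and global duality,
\begin{equation}\label{frac}
\langle c,\Xi\rangle_K\equiv\pm\,\mathrm{inv}_\ell(\bar v\cup\Xi)\pmod\cO.
\end{equation}
Note that $\partial\bar v$ is the localization $c_\ell$ of $c$.

Inertia has no invariants on $I\otimes L$, so $\Lambda_a\otimes I\otimes L$ has no cohomology over $K_\ell$. The $G$-invariants of $I\otimes L/\cO$ form a copy of $\cO/d$, generated by
\[
\varepsilon=1-\frac1d\sum_{\delta\in G}\delta.
\]
Hence the localization of $\tilde\xi_a$ is $\partial(\beta_a'\otimes\varepsilon)$ for some $\beta_a'\in\Lambda_a$. Shapiro's isomorphism restricts a cocycle to $K'$ and takes the coefficient of $1\in G$. So condition (2) says that
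\[
(1-d^{-1})(\Phi-1)\beta_a'\equiv d^{-1}(\Phi-1)\beta_a\pmod{(\Phi-1)\Lambda_a}.
\]
As $\Phi-1$ is injective, we get $\beta_a'\equiv-\beta_a\pmod d$.

Locally at $\ell$ we now have $\Xi=\pm\partial\Upsilon$, where
\[
\Upsilon=\partial(\beta_1\otimes\varepsilon)\cup(\beta_2\otimes\varepsilon)\in\rH^1(K_\ell,\Lambda_1\otimes\Lambda_2\otimes L/\cO).
\]
Its value on inertia is
\[
\Upsilon(s)=[(s-1)\varepsilon,\varepsilon]\,\beta_1\otimes\beta_2=(1-d^{-1})\,\beta_1\otimes\beta_2.
\]
By the Leibniz rule, $\bar v\cup\partial\Upsilon=\pm\,c_\ell\cup\Upsilon$. The class $c_\ell$ is unramified. So the invariant of $c_\ell\cup\Upsilon$ is $\pm(c(\Phi),\Upsilon(s))$, where $s$ is used to trivialize $\cO(1)$. Together with \eqref{frac}, this gives
\[
0=\langle c,\Xi\rangle_K\equiv\pm\,d^{-1}\big(c(\Phi),\beta_1\otimes\beta_2\big)\pmod\cO.
\]
This proves Proposition \ref{key}.\qed

\appendix
\section{Two facts on Siegel modular forms of degree two}
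Let $\sigma$ be an irreducible algebraic representation of $\GL_2(\C)$. Its \emph{degree} is the integer $\kappa$ such that a scalar matrix $t$ acts by $t^\kappa$. Let $\fH_2$ be the Siegel upper half space.

\subsection{Formal Fourier-Jacobi series}
Let $\rho$ be a representation of $\Sp_4(\Z)$ with finite image. Consider a formal series
\[
\mathcal F=\sum_{T\geq0}A(T)\e(\tr(T\Omega)/N)=\sum_{m\geq0}\Psi_m(\tau,z)\e(m\tau'/N)
\]
with coefficients in $\sigma\otimes\rho$. We call it a \emph{symmetric formal Fourier-Jacobi series} if each $\Psi_m$ converges on $\fH\times\C$, and the transformation law of weight $\sigma$ and type $\rho$ holds termwise under the Jacobi group and under the Siegel parabolic subgroup. The Jacobi group is generated by $(S,1)$ and its intersection with the Siegel parabolic subgroup.

\begin{proposition}\label{A1}
Every symmetric formal Fourier-Jacobi series converges to a Siegel modular form of weight $\sigma$ and type $\rho$.
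\end{proposition}
\begin{proof}
When $\sigma$ is a power of $\det$ and $\rho$ is arbitrary, this is the main theorem of \cite{BR}. The extension to general $\sigma$ is indicated there, and we include the reduction.

Fix $\Omega_0\in\fH_2$. The Hodge line bundle is ample on the Satake compactification. So for some $l$ there are modular forms $G_1,\dots,G_{\dim\sigma}$ of level three and weight $\sigma^\vee\otimes\det^l$ whose determinant $\delta$ is non-zero at $\Omega_0$. Each $G_i$ is a component of a form on $\Sp_4(\Z)$ whose type is the regular representation of $\Sp_4(\F_3)$. Contracting that form with $\mathcal F$ gives a symmetric formal Fourier-Jacobi series of scalar weight, which converges. By Cramer's rule, $\delta\mathcal F$ converges.

The meromorphic function $\tilde{\mathcal F}=(\delta\mathcal F)/\delta$ does not depend on the choices, so it is holomorphic on $\fH_2$. It is modular for a subgroup of finite index. By the Koecher principle its Fourier expansion is supported on $T\geq0$. Formal series with this support form an integral domain, so the expansion is $\mathcal F$. Finally, the Jacobi group and the Siegel parabolic subgroup generate $\Sp_4(\Z)$.
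\end{proof}

\subsection{A bound for Fourier coefficients}
The following consequence of unitarity is in the spirit of \cite{DHL}.

\begin{proposition}\label{A2}
Let $\mathcal F=\sum A(T)\e(\tr(T\Omega)/N)$ be a cusp form of weight $\sigma$ on a congruence subgroup, and let $\kappa$ be the degree of $\sigma$. Fix $T$. As $\ell$ runs over the primes modulo which $T$ is anisotropic, we have $A(\ell T)=O(\ell^{\kappa/2-1})$.
\end{proposition}
\begin{proof}
Multiplying $N$ and $T$ by the same integer, we may assume that the group is the principal congruence subgroup $\Gamma$ of level $N$. For $\ell\nmid2N$, define
\[
\mathsf T_\ell\mathcal F(\Omega)=\sum_\gamma\ell^{\kappa/2}\sigma(C\Omega+D)^{-1}\mathcal F(\gamma\Omega),
\]
where $\gamma=\sm{*}{*}{C}{D}$ runs over $\Gamma\backslash\Gamma\,\mathrm{diag}(1,1,\ell,\ell)\,\Gamma$.

The $\ell^3$ cosets of the matrices $\sm{1}{NB}{0}{\ell}$ contribute $\ell^{3-\kappa/2}A(\ell T)$ to the coefficient of index $T$. Every other coset is represented by an element of $\Sp_4(\Z)$ times an integral matrix $\sm{U}{*}{0}{*}$ with $\ell\mid\det U$. It contributes only to integral forms ${}^tUT'U/\ell$ with $T'$ integral. Such a form vanishes modulo $\ell$ on the kernel of $U$ modulo $\ell$, so it is not $T$. Hence the coefficient of index $T$ in $\mathsf T_\ell\mathcal F$ is $\ell^{3-\kappa/2}A(\ell T)$.

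The space of cusp forms is finite dimensional. It therefore suffices to show that $\mathsf T_\ell$ has operator norm $O(\ell^2)$ for the Petersson product. On the spherical vectors of a unitary cuspidal representation of $\mathrm{GSp}_4$, the corresponding adelic operator acts by $\ell^{3/2}$ times the sum of the four spin Satake parameters. The local component at $\ell$ is unitary, and it is infinite dimensional by strong approximation. By the classification of unitary representations \cite[Theorem 4.4]{ST}, the spin parameters of such a spherical representation have absolute value at most $\ell^{1/2}$. So the norm is at most $4\ell^2$.
\end{proof}

\end{document}
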